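\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathcal R}
\newcommand{\UU}{\mathcal U}
\newcommand{\F}{\mathbb F}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Alg}{\mathbb A}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathfrak M}
\newcommand{\prog}{\mathfrak p}
\newcommand{\bc}{\mathbf c}
\newcommand{\bv}{\mathbf v}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Comp}{\operatorname{Comp}}
\newcommand{\law}{\operatorname{law}}

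\title{Enforceable factors beyond the hyperfinite one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the hyperfinite II$_1$ factor $\R$ is one of continuum many II$_1$ factors that are the enforceable models of their universal theories. In fact, every separable $\R^\UU$-embeddable algebra is contained in a separable II$_1$ factor whose embeddings into its own ultrapower are all unitarily conjugate. We also show that an effectively axiomatized theory of tracial von Neumann algebras has an enforceable structure if and only if it has the joint embedding property and all of its models are of type I.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Building a structure by means of a game is a classical method of model theory \cite{Hodges}, which Goldbring \cite{G} brought to operator algebras. To describe it, fix a theory $T$ of tracial von Neumann algebras and countably many constants, standing for elements of the unit ball. A \emph{condition} is a finite set of strict inequalities about $2$-norms of $*$-polynomials in the constants that can be satisfied in a model of $T$. Two players, $\forall$ and $\exists$, alternately choose larger and larger conditions. In the limit they describe a separable algebra, the \emph{compiled structure}. A property is \emph{enforceable} if $\exists$ can guarantee that the compiled structure has it, and an algebra $E$ is \emph{enforceable for $T$} if being isomorphic to $E$ is enforceable. In that case $T$ has the same universal consequences as the theory of $E$.

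Goldbring proved that $\R$ is the enforceable model of its universal theory. He also proved that $\R$ is enforceable among all tracial von Neumann algebras if and only if the Connes Embedding Problem has a positive solution \cite[Section 5.1]{G}. That problem has since been solved in the negative \cite{MIP}. Two questions remain. Is $\R$ the only II$_1$ factor that is enforceable for some theory? And which of the theories that one can actually write down have an enforceable structure? This paper answers both.

A separable II$_1$ factor $E$ has the \emph{Jung property} if every embedding $E\to E^\UU$ is unitarily conjugate to the diagonal one. Building on \cite{Jung}, Atkinson and Kunnawalkam Elayavalli \cite{AKE} showed that $\R$ is the only $\R^\UU$-embeddable factor with this property; see also \cite{AGKE}. Whether there is any other example is recorded as an open problem in \cite{Peterson}.

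\begin{main}\label{A}
Every separable $\R^\UU$-embeddable tracial von Neumann algebra embeds into a separable II$_1$ factor $E$ that has the Jung property and is the enforceable model of $\Th_\forall(E)$. There are continuum many such factors, with pairwise distinct universal theories. They can all be taken to be models of any given effective universal theory that holds in $\R$.
\end{main}

Effective theories are defined below. They include all theories with a computably enumerable (c.e.) set of axioms. For these we have a complete classification.

\begin{main}\label{B}
For an effective theory $T$ of tracial von Neumann algebras, the following are equivalent:
\begin{enumerate}
\item Some algebra is enforceable for $T$.
\item $T$ has the joint embedding property (JEP) and every model of $T$ is of type I.
\end{enumerate}
\end{main}

The case of the theory of all tracial von Neumann algebras is the problem of the existence of the enforceable II$_1$ factor, studied in \cite{G,G2,Peterson}. Theorem \ref{B} says that there is no such factor, and that no effective list of further axioms produces one. Applied to $\Th_\forall(\R)$, it recovers the theorem of Goldbring and Hart \cite{GH} that this theory is not computable. The corresponding noncomputability result for locally universal algebras is due to Arulseelan and Manzoor \cite{AM}.

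Here is the idea behind Theorem \ref{A}. Suppose that a program prints a tuple of matrices. We show that the tuple is determined, up to unitary conjugacy and a prescribed error, by a condition that can be computed from the \emph{text} of the program, however long the program runs. We then pass to a nonstandard model of arithmetic and form the algebra of those matrices, possibly of nonstandard size, that are printed there by standard programs. Its tuples are determined by standard conditions, and this gives the Jung property.

Both theorems rest on a compression theorem, whose plan comes from $\mathrm{MIP}^*=\mathrm{RE}$ \cite{MIP}: introspection \cite{NW}, low-degree encoding, parallel repetition, and self-reference. Compression for infinite-dimensional strategies is developed in \cite{MNY} and in Lin's proof of $\mathrm{MIP}^{\mathrm{co}}=\mathrm{coRE}$ \cite{Lin}. We need more than a statement about values of games, since the improved solution must lie in the given factor and close to the given solution. We therefore prove the version that we use. The one deep result that we take from this literature is the soundness of the tensor code test \cite{Tensor}.

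The paper is organized as follows. Section 2 introduces systems of relations among symmetries and some ways of rewriting them. Section 3 proves the compression theorem and iterates it. Theorem \ref{A} is proved in Section 4 and Theorem \ref{B} in Section 5.

\subsection{Preliminaries, notations, and conventions}

Theories are consistent extensions of the theory of tracial von Neumann algebras. Embeddings are unital and trace-preserving, and $\UU$ is a nonprincipal ultrafilter on $\mathbb N$. \emph{The letter $M$ always denotes a separable McDuff II$_1$ factor.} Every separable tracial von Neumann algebra embeds into such a factor. Corners of $M$ and relative commutants of unital matrix subalgebras of $M$ are again McDuff. Given a finite subset of $M$, we can write $M=M_0\bar\otimes\R$ with that subset as close to $M_0$ as we like. For tuples, $d(a,b):=\max_i\|a_i-b_i\|_2$.

The \emph{law} of a tuple of contractions is its family of $*$-moments, a point of a countable product of discs. A set of laws is \emph{effectively closed} if its complement in this product is a c.e.\ union of rational basic open sets. The set of all laws of $\ell$-tuples is effectively closed. By compactness, emptiness of an effectively closed set is uniformly semidecidable, and effective closedness is preserved on passing to subtuples. We call $T$ \emph{effective} if the laws of $\ell$-tuples in its models form an effectively closed set, uniformly in $\ell$. By the completeness theorem \cite{BP}, this holds if $T$ has a c.e.\ set of axioms.

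From \cite[Section 2]{G} we use the following facts. Properties forced by a condition are closed under countable conjunction. Being a model of $T_\forall$ is enforceable. If $T$ has JEP, then there is a complete theory $T^f$ such that being a model of $T^f$ is enforceable.

A \emph{symmetry} is a self-adjoint unitary. A \emph{measurement} is a finite family $A=(A_a)$ of positive elements with sum $1$; it is \emph{projective} if they are projections. Two measurements define a probability distribution $\tau(A_aB_b)$ on pairs of outcomes, and they \emph{agree} with probability $\langle A,B\rangle:=\sum_a\tau(A_aB_a)$. Applying the same function to both outcomes cannot decrease this probability. When the outcomes lie in $\F_2^n$, set
\[
\widehat A(\xi):=\sum_a(-1)^{\xi\cdot a}A_a,\qquad
\rho(A,B):=\max_\xi\|\widehat A(\xi)-\widehat B(\xi)\|_2 .
\]
A projective measurement on $\F_2^n$ is thus the same as an $n$-tuple of commuting symmetries. We have $\tau(\widehat A(\xi)\widehat B(\xi))\geq2\langle A,B\rangle-1$, and the average of the left side over $\xi$ is $\langle A,B\rangle$. Hence
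\begin{equation}\label{agree}
\rho(A,B)^2\leq4(1-\langle A,B\rangle),\qquad
1-\langle A,B\rangle\leq\rho(A,B)\ \text{ if $B$ is projective}.
\end{equation}

Finally, for $s\geq2$ we write $\eta\lesssim_s\epsilon$ if $\eta\leq Ks^K\epsilon^{1/K}$ for an absolute integer $K$. Such estimates can be composed a bounded number of times and, by concavity, can be averaged. In the proof of such an estimate, ``small'' and ``close'' refer to a bound of the asserted form.

\section{Systems of symmetries}

\subsection{Rounding in McDuff factors}

We begin with three perturbation lemmas. We regard a measurement $a=(a_\alpha)$ in $M$ as an element of $\widetilde M:=\bigoplus_\alpha M$, equipped with the trace $\Tr:=\sum_\alpha\tau$. Elements of $M$ are regarded as constant families.

\begin{lemma}\label{absorb}
Suppose that $1-\Tr(a^2)\leq\gamma$, where $0<\gamma\leq1/8$. Let $p:=1_{(\nu,1]}(a)$, where $1/4\leq\nu\leq1/2$. Then
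\[
|\Tr(p)-1|\leq\Tr(a(1-p))+\Tr(p(1-a))\leq4\gamma .
\]
Moreover, for every finite set $F$ of contractions in $M$, there is an embedding $\theta$ of $p\widetilde Mp$, with its normalized trace, into $M$ such that
\[
|\tau(\theta(y)x)-\Tr(a^{1/2}ya^{1/2}x)|=O(\sqrt\gamma)
\]
for all $x\in F$ and all contractions $y\in p\widetilde Mp$.
\end{lemma}

\begin{proof}
The first assertion follows from functional calculus. Place $\widetilde M$ on the diagonal of $M\otimes M_D$, with $D\geq2$, and extend $\Tr$ accordingly. The element $v:=\sum_\alpha a_\alpha^{1/2}\otimes e_{\alpha1}$ satisfies $v^*v=1\otimes e_{11}$ and $\Tr(v^*pv)\geq1-4\gamma$.

Write $M=M_0\bar\otimes\R$ with $F$ within $\sqrt\gamma$ of the unit ball of $M_0$. Choose a projection $q\in\R\otimes M_D$ with $\Tr(q)=\Tr(p)$ that lies above or below $1\otimes e_{11}$. Then $b:=pvq$ satisfies $\|b-v\|_2=O(\sqrt\gamma)$. Extend the polar part of $b$ to a partial isometry $w$ from $q$ onto $p$. We have $\|w-b\|_2^2\leq\Tr(q)-\Tr(b^*b)=O(\gamma)$.

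An isomorphism $q(\R\otimes M_D)q\cong\R$ induces an isomorphism $\kappa:q(M\otimes M_D)q\to M$ with $\kappa(xq)=x$ for $x\in M_0$. Set $\theta(y):=\kappa(w^*yw)$. For contractions $x\in M_0$, the number $\tau(\theta(y)x)=\Tr(w^*ywx)/\Tr(p)$ is within $O(\sqrt\gamma)$ of $\Tr(v^*yvx)$, as required.
\end{proof}

\begin{lemma}\label{commute}
If $x_1,\dots,x_r\in M$ are symmetries with $\|[x_i,x_j]\|_2\leq\epsilon$ for all $i,j$, then there are commuting symmetries $y_1,\dots,y_r\in M$ with $d(x,y)\lesssim_r\epsilon$.
\end{lemma}

\begin{proof}
For $\alpha\in\F_2^r$, let $a_\alpha:=v_\alpha^*v_\alpha$, where
\[
v_\alpha:=\tfrac12(1+(-1)^{\alpha_r}x_r)\cdots\tfrac12(1+(-1)^{\alpha_1}x_1).
\]
This is a measurement. The element $x_i':=\sum_\alpha(-1)^{\alpha_i}a_\alpha$ is obtained from $x_i$ by successively applying the maps $y\mapsto\frac12(y+x_jyx_j)$ for $j<i$. Thus $\|x_i'-x_i\|_2\leq r\epsilon$, and the union bound gives
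\[
1-\Tr(a^2)\leq\sum_i\tfrac12(1-\|x_i'\|_2^2)\leq r^2\epsilon .
\]
We may assume that $r^2\epsilon\leq1/8$. Apply Lemma \ref{absorb} and set $y_i:=\theta(((-1)^{\alpha_i}p_\alpha)_\alpha)$. Then $\tau(y_ix_i)$ is close to $\tau(x_i'x_i)$, and hence to $1$.
\end{proof}

A \emph{Pauli family} consists of projective measurements $X^i,Z^i$ on $\F_2^k$, for $i\leq r$, such that those with different superscripts commute and
\begin{equation}\label{pauli}
\widehat X^i(\xi)\widehat Z^i(\xi')=(-1)^{\xi\cdot\xi'}\widehat Z^i(\xi')\widehat X^i(\xi).
\end{equation}
It generates a copy of $M_{2^{kr}}$. For $k=1$ it is a list of $r$ anticommuting pairs of symmetries.

\begin{lemma}\label{roundpauli}
Suppose that projective measurements $X^i,Z^i$ in $M$ satisfy all of these commutation relations between Fourier transforms to within $\epsilon$ in $2$-norm. Then they are within $O(r\epsilon)$, in $\rho$, of a Pauli family in $M$. The constant does not depend on $k$.
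\end{lemma}

\begin{proof}
First let $r=1$, and let $X_0,Z_0$ be the standard Pauli pair in $M_{2^k}$. In $M\otimes M_{2^k}$, consider the symmetries
\[
C:=\sum_\xi\widehat Z(\xi)\otimes(X_0)_\xi,\qquad
C':=\sum_\xi\widehat X(\xi)\otimes(Z_0)_\xi .
\]
Fix an argument of the Fourier transforms and omit it from the notation. Conjugation by $C$ fixes $\widehat Z\otimes1$ and $1\otimes\widehat X_0$, sends $1\otimes\widehat Z_0$ to $\widehat Z\otimes\widehat Z_0$, and sends $\widehat X\otimes1$ to within $\epsilon$ of $\widehat X\otimes\widehat X_0$. The same holds for $C'$ with $X$ and $Z$ exchanged. Hence $U:=CC'C$ conjugates $1\otimes\widehat X_0$ and $1\otimes\widehat Z_0$ to within $O(\epsilon)$ of $\widehat X\otimes1$ and $\widehat Z\otimes1$.

For general $r$, form $U_i$ in this way, using a separate matrix leg for each $i$. It commutes with the other legs, and commutes to within $O(\epsilon)$ with the Fourier transforms of the other pairs. So $U_1\cdots U_r$ conjugates the standard Pauli family to within $O(r\epsilon)$ of the given measurements. Since $M$ is McDuff, we can embed $M\otimes M_{2^{kr}}$ into $M$ while moving these finitely many Fourier transforms arbitrarily little.
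\end{proof}

\subsection{Introducing systems}

\begin{df}
A \emph{relation} is a requirement of one of two kinds on a tuple of distinct variables, which range over symmetries.
\begin{itemize}
\item A \emph{Boolean relation} is given by a Boolean circuit. It requires that the variables commute and that their joint measurement be supported on the accepted strings.
\item A \emph{conjugation relation} has the form $wxw=y$.
\end{itemize}
A \emph{system} is a finite list of variables and relations, and its \emph{size} is the length of its description.
\end{df}

Given an assignment of symmetries in $M$, the \emph{defect} of a relation is the $d$-distance from its tuple to the tuples in $M$ that satisfy it (or $2$, if there are none). For a conjugation relation, this is within a factor of $3$ of $\|wxw-y\|_2$. An \emph{$\epsilon$-solution} is an assignment whose defects are all at most $\epsilon$.

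We use two abbreviations. Anticommutation of $x$ and $y$ is expressed by $x'=-x$ and $yxy=x'$, with $x'$ a new variable. Next, let $e$ be a spectral projection of a commuting tuple $t$, described by a circuit. By ``$x=x'$ on $e$'' we mean the two Boolean relations $y=ex+1-e$ and $y=ex'+1-e$, imposed on $(t,x,y)$ and $(t,x',y)$, with $y$ new. They do not require $x$ and $x'$ to commute.

When we transform a system $P$ into a system $P'$, the two will share a distinguished tuple $z$ of variables. Distances between their approximate solutions refer to $z$ only. We say that \emph{solutions lift} if, for each solution of $P$ in a tracial von Neumann algebra $N$, there is a solution of $P'$ in some $M_D(N^{\bar\otimes k})$ in which $z$ has the same law. Lifts can be composed, and a solution in $\R$ lifts to a solution in $\R$.

\begin{rmk}\label{equations}
A system is equivalent to a finite set of $*$-polynomial equations with integer coefficients, including $x=x^*$ and $x^2=1$ for each variable. An $\epsilon$-solution satisfies them to within a computable multiple of $\epsilon$. Conversely, from $\epsilon$ we can compute $\epsilon'>0$ such that contractions in $M$ satisfying them to within $\epsilon'$ are within $\epsilon$ of an $\epsilon$-solution. Indeed, functional calculus produces symmetries. For each Boolean relation, Lemma \ref{commute} produces a nearby commuting tuple, which we correct on the small projection where it is rejected.
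\end{rmk}

Polynomial equations can in turn be expressed by systems. A translation of a similar kind appears in \cite{DM}.

\begin{lemma}\label{coding}
From a noncommutative polynomial $f(z)$ with integer coefficients, one can compute a system $S_f$ containing $z$ whose solutions all satisfy $f(z)=0$. Moreover, whenever symmetries $z$ in $N$ satisfy $f(z)=0$, the tuple $1\otimes z$ extends to a solution of $S_f$ in some $M_D\otimes N$.
\end{lemma}

\begin{proof}
Introduce unitary unknowns $u_i$ for $\pm w$, where $w$ ranges over $1$, the variables, and the subwords of the words of $f$. The definitions of these unknowns and the equation $f=0$ can all be written in the form
\begin{equation}\label{sumform}
\sum_{\alpha\in\F_2^r}u_{i(\alpha)}^*u_{j(\alpha)}=0 .
\end{equation}
Negation and multiplication by a variable need two terms. For $f=0$, write $2f$ as a sum of signed words and pad it with copies of $1+(-1)$.

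Take anticommuting symmetries $X,Z$ that commute with $z$. They identify the ambient algebra with $M_2\otimes N'$. The symmetries that anticommute with $Z$ are precisely the elements $s(u):=e_{21}\otimes u+e_{12}\otimes u^*$ with $u\in N'$ unitary. We have $s(1)=X$ and $s(z_i)=Xz_i$. We may thus represent each $u_i$ by a variable $s_i=s(u_i)$.

For each equation \eqref{sumform}, add a Pauli family $X_l,Z_l$ of $2r$ symmetries commuting with $X$, $Z$, and all the $s_i$. Let $e_\alpha$ be the joint spectral projections of the $Z_l$. Add variables $s',s''$ with $s'=s_{i(\alpha)}$ and $s''=s_{j(\alpha)}$ on $e_\alpha$. For $q:=\frac{1+Z}2\prod_l\frac{1+X_l}2$, we have
\[
qs's''q=2^{-r}q\sum_\alpha u_{i(\alpha)}^*u_{j(\alpha)} .
\]
Thus \eqref{sumform} says that $s'qs'$ and $s''qs''$ are orthogonal. This is expressed by a variable for $1-2q$, two conjugation relations, and a Boolean relation. For the last assertion, realize the auxiliary Pauli families on separate matrix legs.
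\end{proof}

When several systems $S_f$ are used together, their auxiliary variables are taken to be disjoint.

Call a system \emph{ternary} if every variable occurs in a relation, and each relation is Boolean, has three variables, and accepts some string. The second half of the next proof is a subdivision argument in the style of \cite{MS}.

\begin{lemma}\label{ternary}
From a system $P$ of size $s$, one can compute in polynomial time a ternary system $P'$ containing the variables of $P$, such that solutions lift and every $\epsilon$-solution of $P'$ in $M$ restricts to an $\eta$-solution of $P$ with $\eta\lesssim_s\epsilon$.
\end{lemma}

\begin{proof}
Add the Mermin--Peres magic square. This is a system of six Boolean relations on nine variables that has a solution in $M_4$ and forces two of its variables $X,Z$ to anticommute. Replace each relation $wxw=y$ by the following requirements:
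\begin{itemize}
\item $X$ and $Z$ commute with each of $w,x,y$, and $w'=wX$;
\item $x'=x$ on $\frac{1+Z}2$ and $x'=y$ on $\frac{1-Z}2$;
\item $w'$ commutes with $x'$.
\end{itemize}
Given the first two, the third is equivalent to $wxw=y$. These deductions have bounded length, so they increase errors by a bounded factor.

Now replace each Boolean relation as follows. Add a variable and a relation for each gate, require the output gate to accept, and require each pair among the inputs and gates to commute. Given an $\epsilon$-solution, Lemma \ref{commute} moves these variables to a nearby commuting tuple. By the union bound, the inputs are rejected only on a projection of small trace, on which we correct them. Finally, pad relations with new variables to make them ternary.
\end{proof}

\subsection{Sampled systems}

We next describe exponentially many relations at once.

\begin{df}
A \emph{sampled system} has a \emph{seed} $\omega\in\F_2^r$, finitely many \emph{families}, and finitely many \emph{tests}. A family $x$ consists of variables $x(v)$ for $v\in\F_2^{r_x}$, where $r_x\leq r$. A test imposes a relation on a list
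\[
x_1(L_1\omega),\dots,x_h(L_h\omega),
\]
where the $L_i$ are surjective linear maps. The circuit of a Boolean test may also read $\omega$.
\end{df}

The defect of a test is the average over $\omega$ of the defect of this relation, with the entries of the list treated as distinct variables. The size is the length of the description, with $r$ in unary. Families with $r_x=0$ are ordinary variables, and the distinguished variables are always of this kind.

\begin{lemma}\label{pack}
From a sampled system $Q$ of size $s$, one can compute in polynomial time a system $P$ such that solutions lift and every $\epsilon$-solution of $P$ in $M$ is within $\eta$ of an $\eta$-solution of $Q$ in $M$, where $\eta\lesssim_s\epsilon$.
\end{lemma}

\begin{proof}
Start with a Pauli family of symmetries $X_i,Z_i$, $i\leq r$, and let $e_\omega$ be the joint spectral projections of the $Z_i$. For each family $x$, add a variable $\bar x$ that commutes with all $Z_i$ and with the $X_i$ for $i>r_x$. Its intended value is $\sum_\omega e_\omega\otimes x(\omega_1,\dots,\omega_{r_x})$. An ordinary variable $z$ is identified with $\bar z$.

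For $i\neq j$, the symmetry $\frac{1+Z_i}2+\frac{1-Z_i}2X_j$ is a Boolean function of $Z_i$ and $X_j$. Conjugation by it permutes the $e_\omega$ by an elementary transvection. Every surjective linear map $L$ is a coordinate projection composed with $O(r^2)$ such transvections. So for each entry $x(L\omega)$ of a test, a chain of conjugation relations defines a new variable with intended value $\sum_\omega e_\omega\otimes x(L\omega)$. Impose the test on these variables, with $Z_1,\dots,Z_r$ in place of $\omega$. The intended values show that solutions lift.

Consider an $\epsilon$-solution. By Lemma \ref{roundpauli}, we may assume that the Pauli family is exact, so that $M=M_{2^r}\otimes N$. Each $\bar x$ almost commutes with every element of the finite group generated by the symmetries listed for it. It is thus close to its conditional expectation onto the commutant of that group, and hence to a symmetry in that commutant. This defines symmetries $x(v)\in N$, and all the variables are close to the corresponding intended values. In particular, conjugation tests have small defect.

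For a Boolean test, the commutators of the entries are small on average. Lemma \ref{commute}, applied in $N$ for each $\omega$, gives commuting tuples $y(\omega)$ that are close on average to the entries. The joint measurement of $Z_1,\dots,Z_r$ and $\sum_\omega e_\omega\otimes y(\omega)$ is $\rho$-close to one supported on accepted strings. By \eqref{agree}, the projection on which $y(\omega)$ is rejected has small average trace. Correcting $y(\omega)$ there shows that the test has small defect.
\end{proof}

A \emph{program} is a Turing machine together with an input.

\begin{lemma}\label{tableau}
Given $n$ and a program $\prog$ of length at most $n$, one can compute in time $n^{O(1)}$ a sampled system $Q$, with distinguished variables $z_1,\dots,z_n$, having the following property. Suppose that $\prog$ halts within $2^n$ steps and outputs a system $P$ containing $z_1,\dots,z_n$. Then solutions of $P$ lift to $Q$, and in every $\epsilon$-solution of $Q$ in $M$ the tuple $z$ extends to an $\eta$-solution of $P$ with $\eta\lesssim_{2^n}\epsilon$.
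\end{lemma}

\begin{proof}
A fixed one-tape machine does the following in time $2^{O(n)}$. It simulates $\prog$ and computes the ternary system $P'$ of Lemma \ref{ternary}. It indexes the variables of $P'$ by strings of a fixed length $O(n)$, with $z_i$ the $i$th. For all indices $v_1,v_2,v_3$ and all $\Sigma\subseteq\F_2^3$, it then records at the tape position $(v_1,v_2,v_3,\Sigma)$ whether $P'$ imposes the relation with accepted set $\Sigma$ on these variables. Its computation is a square tableau of side $2^{O(n)}$, determined by its first row and by local rules involving at most four cells.

The system $Q$ has boundedly many families for the bits of the cells, a family $x(v)$ for the variables of $P'$, and auxiliary families indexed by the whole seed. The seed has length $O(n)$. The tests are as follows.
\begin{itemize}
\item Sample four independent cells. Require that their bits commute and obey whichever initial conditions and local rules concern them.
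\item For each $\Sigma$, sample independently a cell and indices $v_1,v_2,v_3$. Let $e$ be the projection expressing that this cell is at position $(v_1,v_2,v_3,\Sigma)$ of the last row and records ``yes''. In three separate tests, require $y_l=ex(v_l)+1-e$. In a fourth, require that $(y_1,y_2,y_3)$ take values in $\Sigma$ on $e$.
\item For each $i\leq n$, sample $v$ and require $x(v)=z_i$ on the scalar projection expressing that $v$ is the $i$th index.
\end{itemize}
Solutions lift, with the cell variables equal to the scalars of the true tableau.

In an $\epsilon$-solution, each individual instance of a test has defect at most $2^{O(n)}\epsilon$. By Lemma \ref{commute}, the cell variables are close to a commuting family. By the union bound, this family obeys all the rules outside a projection of small trace, so it is close to the scalars of the true tableau. The remaining tests now say that $x$ is an approximate solution of $P'$ that is close to $z$ on the distinguished variables. Lemma \ref{ternary} finishes the proof.
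\end{proof}

\section{The compression theorem}

Lemmas \ref{tableau} and \ref{pack} make a system much shorter, at the price of requiring exponentially high accuracy. In this section we recover the accuracy.

\subsection{Repetition}

Fix a ternary system $P$ with variable set $V$ and list of relations $\Lambda$, each of cardinality at most $s$. For $c\in\Lambda$, we write $u\in c$ if $u$ is one of its variables. We write $\Sigma_c$ for its set of accepted strings and $\sigma(u)$ for the bit that $\sigma$ assigns to $u$.

The next lemma is a parallel repetition statement with a polynomial rate, in the spirit of \cite{FK,KV}. Its random spectral cut goes back to Connes \cite{Connes}. What matters is that the final accuracy $\eta$ does not depend on $\gamma$.

\begin{lemma}\label{repeat}
Let $t\geq1$ and $k\geq2st^2$ be integers, and let $\gamma>0$ be smaller than a suitable absolute constant. Suppose that $M$ contains measurements $A^{\bc}$ on $\prod_j\Sigma_{c_j}$ for $\bc\in\Lambda^k$, measurements $B^{\bv}$ on $\F_2^k$ for $\bv\in V^k$, and self-adjoint contractions $x_{j,u}$ for $j\leq k$ and $u\in V$. Assume the following.
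\begin{enumerate}
\item For independent uniform $\bc$ and $\bv$, with probability at least $1-\gamma$, the outcomes $\sigma$ of $A^\bc$ and $\beta$ of $B^\bv$ satisfy $\beta_j=\sigma_j(v_j)$ for all $j$ with $v_j\in c_j$.
\item For uniform $\bc$, $j$, and $u\in c_j$, we have
$\Ex\sum_\sigma(-1)^{\sigma_j(u)}\tau(A^\bc_\sigma x_{j,u})\geq1-\gamma$.
\end{enumerate}
Then there are an index $j$ and an $\eta$-solution $y$ of $P$ in $M$ such that
\[
\eta\lesssim_s1/t,\qquad\max_u\|y_u-x_{j,u}\|_2\lesssim_s\gamma+1/t .
\]
\end{lemma}

\begin{proof}
A \emph{flag} is a random pair $(c,u)$ with $c$ uniform in $\Lambda$ and $u$ uniform in $c$. Averages over $u$ below use this distribution, which gives each variable probability at least $1/(3s)$.

\emph{Step 1: conditioning.} For $0\leq h\leq t$, choose a uniform $h$-element set $S$ of coordinates. Let $(c_i,v_i)$ be a flag for $i\in S$ and be uniform for $i\notin S$, independently over $i$. The density of $(\bc,\bv)$ with respect to the uniform distribution has second moment
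\[
\Ex_{S,S'}(|V|/3)^{|S\cap S'|}\leq(1+sh/k)^h\leq4 .
\]
By Cauchy--Schwarz, the event in (1) now fails with probability at most $2\sqrt\gamma$.

Given $S$ and $\bv_S$, let $a(\bc)$ be the measurement obtained from $A^\bc$ by reporting $(\sigma_i(v_i))_{i\in S}$. We regard it as an element of $\widetilde M=\bigoplus_{\F_2^S}M$, and take $2$-norms with respect to $\Tr$. Set
\[
a:=\Ex[a(\bc)\mid S,\bv_S],\qquad F_h:=\Ex\Tr(a^2).
\]
Given $(S,\bv_S)$, the tuples $\bc$ and $\bv$ are independent. So $a$ agrees with the similarly averaged measurement reporting $\beta_S$ with average probability at least $1-2\sqrt\gamma$. Cauchy--Schwarz gives $F_h\geq1-4\sqrt\gamma$. Since $F_0=1$ and $F_t\geq0$, we may fix $h<t$ with $F_h-F_{h+1}\leq1/t$.

\emph{Step 2: one more coordinate.} Add a uniform $j\notin S$ to the data $(S,\bv_S)$. For $c\in\Lambda$ and $\sigma\in\Sigma_c$, take the part of $a(\bc)$ that comes from outcomes with $j$th entry $\sigma$, and let $b^c_\sigma\in\widetilde M$ be its conditional mean given also $c_j=c$. Put $a^c:=\sum_\sigma b^c_\sigma$. The $c_j$ with $j\notin S$ are independent and $\|a(\bc)\|_2\leq1$. Bessel's inequality therefore gives
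\[
\Ex_j\Ex_c\|a^c-a\|_2^2\leq\frac1{k-h}\leq\frac1t .
\]

For $u\in V$ and $i\in\F_2$, let $b^u_i$ be the average of $\sum_{\sigma(u)=i}b^c_\sigma$ over the relations $c\ni u$. The pair $(b^u_0,b^u_1)$ is the averaged measurement attached to $S\cup\{j\}$ and $(\bv_S,u)$. By Jensen's inequality,
\[
F_{h+1}=\Ex\|b^u_0+b^u_1\|_2^2-2\Ex\Tr(b^u_0b^u_1)
\leq F_h+\frac1t-2\Ex\Tr(b^u_0b^u_1).
\]
Hence $\Ex\Tr(b^u_0b^u_1)\leq1/t$. Also, $\bc$ is uniform and independent of $j$, so (2) says that $\Ex\Tr((b^u_0-b^u_1)x_{j,u})\geq1-\gamma$. By Markov's inequality, we can fix $(S,\bv_S,j)$ such that
\begin{gather}
\Ex_c\|a^c-a\|_2^2+\Ex_u\Tr(b^u_0b^u_1)\leq8/t,\label{r1}\\
1-\Tr(a^2)\leq16\sqrt\gamma,\qquad
\Ex_u\bigl(1-\Tr((b^u_0-b^u_1)x_{j,u})\bigr)\leq4\gamma.\label{r2}
\end{gather}

\emph{Step 3: rounding.} Write $\approx$ for equality up to an error of $2$-norm $\lesssim_s1/t$. Say that $(c,\sigma)$ and $(c',\sigma')$ \emph{conflict} if they assign different bits to a common variable. We have $b^c_\sigma\leq s\,b^u_{\sigma(u)}$ for $u\in c$, and $\|bb'\|_2^2\leq\Tr(bb')$ for positive contractions $b,b'$. So \eqref{r1} gives $a^c\approx a$, and $b^c_\sigma b^{c'}_{\sigma'}\approx0$ for conflicting pairs. It follows that $[a,b]\approx0$ for each $b=b^c_\sigma$.

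Let $g_\nu(\lambda):=\lambda^{-1/2}$ for $\lambda>\nu$, and $0$ otherwise. For $\lambda,\lambda'\in[0,1]$,
\[
\int_{1/4}^{1/2}|g_\nu(\lambda)^2-g_\nu(\lambda')^2|^2\,d\nu=O(|\lambda-\lambda'|).
\]
Integrate this against the joint spectral measure, at the vector $b$, of left and right multiplication by $a$. Since $\|b\|_2\leq1$, Cauchy--Schwarz gives
\[
\int_{1/4}^{1/2}\|[g_\nu(a)^2,b]\|_2^2\,d\nu=O(\|[a,b]\|_2).
\]
Choose $\nu$ such that $g:=g_\nu(a)$ satisfies $[g^2,b^c_\sigma]\approx0$ for all $c,\sigma$. Put $p:=gag=1_{(\nu,1]}(a)$. By \eqref{r2} and Lemma \ref{absorb}, we have $\frac12\leq\Tr(p)\leq\frac32$.

The elements $gb^c_\sigma g$ of $p\widetilde Mp$ are positive and of norm at most $4$. They satisfy $\sum_\sigma gb^c_\sigma g\approx p$, and products of conflicting ones are $\approx0$. For fixed $c$, they are therefore at most eight almost orthogonal, almost idempotent elements. Taking spectral projections and orthogonalizing them in turn, we find a projective measurement on $\Sigma_c$ in $p\widetilde Mp$ that is $\approx(gb^c_\sigma g)_\sigma$. Its symmetries $y^c_u$, for $u\in c$, satisfy $c$ exactly. Moreover $y^c_u\approx y^{c'}_u$ whenever $u$ belongs to both $c$ and $c'$. Choosing one of them as $y'_u$ for each $u$, we obtain an assignment whose defects are $\lesssim_s1/t$.

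\emph{Step 4: returning to $M$.} Let $y_u:=\theta(y'_u)$, where $\theta$ is given by Lemma \ref{absorb} for the elements $x_{j,u}$. As $\theta$ is an embedding, the defects are still $\lesssim_s1/t$. We have $y'_u\approx g(b^u_0-b^u_1)g$, so
\[
a^{1/2}y'_ua^{1/2}\approx p(b^u_0-b^u_1)p .
\]
Since $b^u_0+b^u_1\approx a$ and both have trace $1$, we also have $\Tr((b^u_0+b^u_1)(1-p))\lesssim_s\gamma+1/t$. By Cauchy--Schwarz and Lemma \ref{absorb}, it follows that
\[
|\tau(y_ux_{j,u})-\Tr((b^u_0-b^u_1)x_{j,u})|\lesssim_s\gamma+1/t .
\]
Now use \eqref{r2} and the inequality $\|y_u-x_{j,u}\|_2^2\leq2-2\tau(y_ux_{j,u})$.
\end{proof}

\subsection{Vector systems}

Fix $k$. A \emph{vector variable} ranges over projective measurements on $\F_2^k$, that is, over $k$-tuples of commuting symmetries. A \emph{vector system} has vector variables, distinguished ordinary variables, and $k$ further ordinary variables $w_1,\dots,w_k$. Its requirements are of three kinds.
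\begin{itemize}
\item A \emph{bitwise relation} requires that some vector variables commute and that their outcomes be accepted by a given satisfiable circuit in each of the $k$ coordinates. Its defect is the $\rho$-distance to the tuples that satisfy it.
\item A \emph{Pauli relation} requires \eqref{pauli} of two vector variables. Its defect is the largest error over all $\xi,\xi'$.
\item A \emph{link} requires $x_j=w_jzw_j$ for all $j$, where $x=(x_1,\dots,x_k)$ is a vector variable and $z$ is distinguished. Its defect is $\Ex_j\|x_j-w_jzw_j\|_2$.
\end{itemize}
We assume that each vector variable occurs in a bitwise relation. The description of a vector system, and hence its size, does not involve $k$.

\begin{lemma}\label{vector}
There is an absolute constant $K$ with the following property. From a ternary system $P$ of size $s$, one can compute in polynomial time a vector system in which the variables of $P$ are distinguished and to which solutions lift, for every $k$. If $k\geq Kst^2$ and $\epsilon\leq s^{-K}$, then every $\epsilon$-solution in $M$ is at distance $\lesssim_s\epsilon+1/t$ from an $\eta$-solution of $P$ in $M$ with $\eta\lesssim_s1/t$.
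\end{lemma}

\begin{proof}
By adding dummy variables and relations, arrange that $V$ and $\Lambda$ are both indexed by $\F_2^r$, with $2^r=O(s)$. The vector variables are $X^i,Z^i$ for $i\leq2r$, together with $\sigma^1,\sigma^2,\sigma^3,\beta,y$, and $x^u,y^u$ for $u\in V$. In each coordinate, read the bits of $Z^1,\dots,Z^r$ as a relation $c$, those of $Z^{r+1},\dots,Z^{2r}$ as a variable $v$, and those of the $\sigma^l$ as a string $\sigma$. Let $[u\in c]\,b$ mean $b$ if $u\in c$, and $0$ otherwise. The requirements are:
\begin{enumerate}
\item[(a)] The $X^i,Z^i$ form a Pauli family.
\item[(b)] Each $\sigma^l$ commutes with the $X^i$ for $i>r$, the variable $\beta$ commutes with the $X^i$ for $i\leq r$, and each $x^u$ commutes with all the $X^i$.
\item[(c)] On $(Z,\sigma,y)$, we have $\sigma\in\Sigma_c$ and $y=[v\in c]\,\sigma(v)$. On $(Z,\beta,y)$, we have $y=[v\in c]\,\beta$.
\item[(d)] On $(Z,\sigma,y^u)$, we have $\sigma\in\Sigma_c$ and $y^u=[u\in c]\,\sigma(u)$. On $(Z,x^u,y^u)$, we have $y^u=[u\in c]\,x^u$.
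\item[(e)] The variable $x^u$ is linked to the distinguished variable $z_u$ representing $u$.
\end{enumerate}

Given a solution of $P$ in $N$, work in $M_{2^{2rk}}\otimes N^{\bar\otimes k}$. Let $e_{\bc,\bv}$ be the joint spectral projections of the $Z^i$. On $e_{\bc,\bv}$, let the $j$th coordinates of $\sigma$, $\beta$, and $x^u$ be given by the variables of $c_j$, the variable $v_j$, and the variable $u$ in the $j$th copy of $N$. Define $y$ and $y^u$ by (c) and (d). Let $z$ be the first copy of the solution, and let $w_j$ implement the transposition $(1\,j)$ in $N^{\bar\otimes k}\rtimes S_k\subseteq M_{k!}(N^{\bar\otimes k})$. This shows that solutions lift.

Now consider an $\epsilon$-solution. By Lemma \ref{roundpauli}, we may assume that (a) holds exactly, so that $M=M_{2^{2rk}}\otimes N$ with $N$ McDuff. Let $\Pi$ be a projective measurement whose three marginals are close to the $\sigma^l$. Each Fourier coefficient of $\Pi$ almost commutes with every element of the group generated by the Fourier coefficients of all the $Z^i$ and of the $X^i$ for $i>r$. The commutant of this group is $\ell^\infty(\Lambda^k)\otimes N$. So the conditional expectation of $\Pi$ onto this algebra is $\rho$-close to $\Pi$, and it is given by measurements $A^\bc$ in $N$. In the same way, $\beta$ yields measurements $B^\bv$ in $N$, and $x^u$ yields a measurement $H^u$ in $N$.

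Fourier transforms of commuting measurements multiply. Hence the measurement $(e_{\bc,\bv}\otimes A^\bc_\sigma)$ is $\rho$-close to the joint measurement of $(Z,\sigma)$ in a nearby exact solution of the first relation in (c). By \eqref{agree}, the two agree with probability close to $1$. This persists if we replace each outcome of $A^\bc$ outside $\prod_j\Sigma_{c_j}$ by a fixed outcome inside it, which we now do. It also persists if we report only $([v_j\in c_j]\,\sigma_j(v_j))_j$. The measurement so obtained is thus $\rho$-close to $y$.

The same is true of the measurement obtained from $(e_{\bc,\bv}\otimes B^\bv_\beta)$ by reporting $([v_j\in c_j]\,\beta_j)_j$. Both have Fourier coefficients close to the same symmetries, so they agree with each other with probability close to $1$. This is hypothesis (1) of Lemma \ref{repeat} in $N$, with $\gamma\lesssim_s\epsilon$.

The same argument applied to (d) shows that, with probability close to $1$, the $j$th bit of $H^u$ equals $\sigma_j(u)$ for all $j$ with $u\in c_j$. Summing the errors over $u$ and using the links, we obtain hypothesis (2) with $x_{j,u}:=E_N(w_jz_uw_j)$.

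Lemma \ref{repeat} gives $j$ and an $\eta$-solution $y'$ in $N$ with $\tau(y'_uw_jz_uw_j)=\tau(y'_ux_{j,u})$ close to $1$. The assignment $(w_jy'_uw_j)_u$ is as required.
\end{proof}

\subsection{Encoding by polynomials}

Let $k=2^m$, where $m\geq18$ has the form $2\cdot3^i$. Let $\F$ be the field $\F_2[X]/(X^m+X^{m/2}+1)$, whose elements we write as $m$ bits, the first being the coefficient of $1$. The following is a case of the main theorem of \cite{Tensor} (Theorems 1.2 and 4.1 there). The base code is the Reed--Solomon code of degree $d$ over the extension of $\F$ of degree $D$, with evaluation set $\F$.

\begin{fact}\label{ldt}
Let $d\in\{1,2\}$ and $D\geq1$. In a tracial von Neumann algebra, suppose that we have projective measurements of the following kinds:
\begin{itemize}
\item $A^u$ on $\F^D$, for $u\in\F^m$;
\item $B^l$ on $D$-tuples of polynomials of degree at most $d$ on $l$, for each axis-parallel line $l$;
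\item $A^{u,u'}$ on $\F^D\times\F^D$, compatible with exchanging $u$ and $u'$.
\end{itemize}
Suppose that, for each direction and uniform $u$, the measurement $A^u$ agrees with the value at $u$ of the line measurement with probability at least $1-\epsilon$. Suppose also that, for each $0\leq i\leq m$, it agrees with the first component of $A^{u,u'}$ with probability at least $1-\epsilon$, where $(u,u')$ is uniform among pairs sharing their first $i$ coordinates.

Then the algebra contains a projective measurement $G$, on $D$-tuples of polynomials on $\F^m$ of individual degree at most $d$, whose value at a uniform $u$ agrees with $A^u$ except with probability $\lesssim_m\epsilon+2^{-m}$.
\end{fact}

In the next proof, the certificate that a polynomial vanishes on the cube is as in \cite{BS}. Testing Pauli relations on a small set of characters is as in \cite{MIP,dlS}.

\begin{lemma}\label{encode}
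From a vector system of size $s$, one can compute in time $(sm)^{O(1)}$ a sampled system to which its solutions, for $k=2^m$, lift. In every $\epsilon$-solution of the sampled system in $M$, the distinguished variables extend to an $\eta$-solution of the vector system with $\eta\lesssim_{sm}\epsilon+2^{-m}$.
\end{lemma}

\begin{proof}
Index the $k$ coordinates by $\{0,1\}^m\subseteq\F^m$. For $a\in\F_2^k$, let $\tilde a:\F^m\to\F$ be its multilinear extension. A \emph{table} $f$ is a list of $m$ families, representing the bits of $f(u)$ for $u\in\F^m$.

To \emph{check a tuple of tables in degree $d$} means to add families for the coefficients of the line polynomials, together with two kinds of tests. The first requires the variables at $u$ and on a line through $u$ to commute and be consistent. The second requires the variables at $u$ and $u'$ to commute, for each distribution of pairs in Fact \ref{ldt}. Given an approximate solution, choose for each point, line, and unordered pair a nearly closest commuting tuple. Each tuple has $(sm)^{O(1)}$ entries, so \eqref{agree} gives the hypotheses of Fact \ref{ldt} with small error.

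\emph{Bitwise relations.} Give each vector variable a table, checked in degree $1$. For each bitwise relation, express acceptance by quadratic equations $g=0$ over $\F_2$ in the inputs and gates, including $a^2-a=0$ for each of these. Add a table for each gate and tables $h_{g,1},\dots,h_{g,m}$ for each equation. Check the tuple of all tables of this relation in degree $2$, and test that
\begin{equation}\label{cube}
g(f(u))=\sum_{i=1}^mh_{g,i}(u)(u_i^2-u_i),
\end{equation}
where $f$ lists the tables of the inputs and gates.

Given an exact solution of the vector system, use the multilinear extensions of its outcomes. Then $g(f)$ vanishes on the cube and has individual degree at most $2$, so polynomial division provides the $h_{g,i}$.

Conversely, given an approximate solution, Fact \ref{ldt} gives a polynomial measurement for each vector variable and for each bitwise relation. A nonzero polynomial of total degree $O(m)$ vanishes at a uniform point with probability $O(m2^{-m})$. So, except with small probability, the outcome for a relation satisfies \eqref{cube} identically, and its restriction to the cube satisfies the relation. The measurement for a variable and the corresponding component of the measurement for a relation are both close, at a uniform point, to the same table. By \eqref{agree} and the same bound on zeros, they agree as polynomials except with small probability.

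Define the value of each vector variable $x$ by restricting its multilinear polynomial to the cube, with outcome $0$ if the restriction is not Boolean. Then all bitwise relations have small defect. Define $\xi_{u,i}\in\F_2^k$ by letting $\xi_{u,i}\cdot a$ be the $i$th bit of $\tilde a(u)$. On average over $u$, the $i$th bit of the table of $x$ at $u$ is close to $\widehat x(\xi_{u,i})$.

\emph{Pauli relations.} For all $i,i'$ and independent $u,u'$, test that the corresponding bits of the tables of $X$ and $Z$ commute up to the sign $(-1)^{\xi_{u,i}\cdot\xi_{u',i'}}$. This uses an auxiliary family and a conjugation test. The exponent can be computed in time $m^{O(1)}$, since it is the $(i,i')$ coordinate of
\[
\prod_{l=1}^m\bigl(u_l\otimes u'_l+(1+u_l)\otimes(1+u'_l)\bigr)\in\F\otimes_{\F_2}\F .
\]
For $a\neq0$, we have $\xi_{u,i}\cdot a=1$ with probability at least $1/(2m)$. By \eqref{agree}, projective measurements $A,B$ on $\F_2^k$ therefore satisfy
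\[
\rho(A,B)^2\leq2m\,\Ex_{u,i}\|\widehat A(\xi_{u,i})-\widehat B(\xi_{u,i})\|_2^2 .
\]
Apply this to the representations $\widehat X$ and $\xi\mapsto(-1)^{\xi\cdot\xi'}\widehat Z(\xi')\widehat X(\xi)\widehat Z(\xi')$, and average over $\xi'=\xi_{u',i'}$. Then fix any $\xi$ and apply it with $X$ and $Z$ exchanged. We find that the error in \eqref{pauli} is small for all $\xi,\xi'$.

\emph{Links.} Let $w(j)$, for $j\in\{0,1\}^m$, be a family. Fix distinct nonzero $t_0,\dots,t_m\in\F$. Lagrange interpolation gives $\kappa_i\in\F$ such that $\tilde a(j)=\sum_i\kappa_i\tilde a(j+t_iu)$ for all $a,j,u$. For a link between $x$ and $z$, add a family $y(j)$. Test that $y(j)$ is the first bit of $\sum_i\kappa_if(j+t_iu)$, where $f$ is the table of $x$, and that $y(j)=w(j)zw(j)$. The maps $(j,u)\mapsto j+t_iu$ are $\F_2$-linear and surjective. In an approximate solution, $y(j)$ is close on average to a product of at most $m(m+1)$ bits of the table, each read at a uniform point. It is therefore close on average to $x_j$.

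An exact solution of the vector system clearly passes the last two groups of tests.
\end{proof}

\subsection{Compression and its iteration}

\begin{thm}[Compression]\label{compress}
There is $n_0$ such that, from $n\geq n_0$ and a program $\prog$ of length at most $n$, one can compute in time $n^{O(1)}$ a system $\Comp(\prog,n)$, with distinguished variables $z_1,\dots,z_n$, having the following property. If $\prog$ halts within $2^n$ steps and outputs a system $P$ containing $z_1,\dots,z_n$, then:
\begin{enumerate}
\item Solutions of $P$ lift to $\Comp(\prog,n)$.
\item Every $2^{-n}$-solution of $\Comp(\prog,n)$ in $M$ is within $n^{-2}$ of a $2^{-n-1}$-solution of $P$ in $M$.
\end{enumerate}
\end{thm}

\begin{proof}
Lemmas \ref{tableau}, \ref{pack}, and \ref{ternary}, in this order, give a ternary system $P_1$ of size $n^{O(1)}$. For an absolute $K_1$ and large $n$, every $2^{-K_1n}$-solution of $P_1$ is within $2^{-n}$ of a $2^{-n-1}$-solution of $P$.

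Let $t:=2^{K_2n}$, where $K_2$ is an absolute constant so large that the accuracy $\eta$ in Lemma \ref{vector} is at most $2^{-K_1n}$. Let $m$ be the least number of the form $2\cdot3^i$ with $2^m\geq t^3$. Apply Lemmas \ref{vector}, \ref{encode}, and \ref{pack} to $P_1$, and call the result $\Comp(\prog,n)$. Solutions lift at every step.

A $2^{-n}$-solution of $\Comp(\prog,n)$ is within $\epsilon$ of an $\epsilon$-solution of the vector system, where $\epsilon=n^{O(1)}2^{-\Omega(n)}$. For large $n$, Lemma \ref{vector} applies and gives a $2^{-K_1n}$-solution of $P_1$. The total distance travelled is $n^{O(1)}2^{-\Omega(n)}$, which is less than $n^{-2}$ for large $n$.
\end{proof}

An \emph{enumerator} is a program that prints relations in the variables $z_1,z_2,\dots$, with indices in unary. It may run forever, or it may halt and return a rational number $\eta>0$.

\begin{prop}\label{tower}
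There is an algorithm that, given an enumerator $e$, an integer $\ell$, and a rational $\delta>0$, returns a system $P$ with distinguished variables $z_1,\dots,z_\ell$ and a rational $\epsilon>0$. If $S$ is the set of relations that $e$ prints, then the following hold.
\begin{enumerate}
\item If $e$ halts and returns $\eta$, then solutions of $S$ lift to $P$, and every $\epsilon$-solution of $P$ in $M$ is within $\delta$ of an $\eta$-solution of $S$ in $M$.
\item If $e$ does not halt, then every $\epsilon$-solution of $P$ in $M$ is within $\delta$ of an exact solution of $S$ in $M$.
\end{enumerate}
\end{prop}

\begin{proof}
By making $e$ wait before it halts, we may assume that $2^{-n}\leq\eta$ if it halts at step $n$. Let $S_n$ be the system on $z_1,\dots,z_n$ printed in the first $n$ steps.

Consider the following machine $F$. Its input is $(G,e,n)$, where $G$ is the code of a machine and $n$ is in binary. If $e$ halts within $n$ steps, then $F$ outputs $S_n$. Otherwise it outputs $S_n\cup\Comp(\prog,n)$, where $\prog$ is the machine $G$ with input $(G,e,n+1)$. The auxiliary variables are taken to be different from all the $z_i$. If $n$ is too small for $\Comp(\prog,n)$ to be defined, then $F$ omits it. Since $F$ never runs $\prog$, its running time is polynomial in $n+|G|+|e|$.

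Let $P_n$ be the output of $F$ on $(F,e,n)$. We can compute $n_1\geq\max(\ell,n_0)$ such that $\sum_{n\geq n_1}n^{-2}<\delta$ and such that, for all $n\geq n_1$, the program for $P_{n+1}$ has length at most $n$ and halts within $2^n$ steps. Return $P:=P_{n_1}$ and $\epsilon:=2^{-n_1}$.

Start with an $\epsilon$-solution of $P$. As long as $e$ has not halted, Theorem \ref{compress} turns a $2^{-n}$-solution of $P_n$ into a $2^{-n-1}$-solution of $P_{n+1}$, moving $z_1,\dots,z_n$ by at most $n^{-2}$. If $e$ halts, we arrive at an $\eta$-solution of $S$. Otherwise each $z_i$ converges in $2$-norm, and the limits satisfy $S$ exactly.

Finally, if $e$ halts, then solutions of $S$ lift by downward induction on $n$. Each step preserves the law of $z_1,\dots,z_n$, and hence the relations in $S_n$.
\end{proof}

\section{Enforceable factors from models of arithmetic}

\subsection{Conditions that determine matrices}

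Let $\Alg:=\bigcup_nM_{2^n}(\mathbb Q(i))\subseteq\R$. Its operations and trace are computable, and the relation $\|x\|\leq r$ is decidable for rational $r$. Its contractions and its unitaries are dense in those of $\R$. We call an element of $\Alg$ \emph{real} if its entries are.

\begin{prop}\label{determine}
There is an algorithm that, given a program $\prog$, an integer $\ell$, and a rational $\delta>0$, returns a rational $\epsilon>0$ and a formula
\[
\varphi(x,y)=\max_{f\in F}\|f(x,y)\|_2,
\]
where $F$ is a finite set of integer $*$-polynomials. If $\prog$ halts and outputs an $\ell$-tuple $a$ of real symmetries in $\Alg$, then:
\begin{enumerate}
\item There is a tuple $y$ of contractions in $\Alg$ with $\varphi(a,y)<\epsilon/2$.
\item For all tuples $x,y$ of contractions in $\Alg$ with $\varphi(x,y)<\epsilon$, there is a unitary $u\in\Alg$ with $d(uxu^*,a)<\delta$.
\end{enumerate}
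\end{prop}

We stress that the algorithm terminates whether or not $\prog$ does.

\begin{proof}
Consider the following enumerator. It runs $\prog$, and loops forever unless $\prog$ outputs a tuple $a$ as above, say in $M_{2^n}(\mathbb Q)$. Each $a_i$ is a rational linear combination of words in the standard Pauli family of $2n$ symmetries. The enumerator forms the equations saying that $2n$ new variables are a Pauli family and that $z_i$ is this combination of words in them. It clears denominators and prints the union $S$ of the corresponding systems from Lemma \ref{coding}.

All unital copies of $M_{2^n}$ in $\R$ are unitarily conjugate. So by Lemma \ref{roundpauli}, the enumerator can compute $\eta'$ such that, for symmetries in $\R$ satisfying the equations to within $\eta'$, the tuple $z$ is within $\delta/4$ of a conjugate of $a$. By compactness of the space of laws, there is $\eta$ such that all $\eta$-solutions of $S$ satisfy the equations to within $\eta'$. The enumerator finds such an $\eta$ by a search, using Remark \ref{equations} and the semidecidability of emptiness. It then halts and returns $\eta$.

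Apply Proposition \ref{tower} to this enumerator and $\delta/4$, obtaining $P$ and $\epsilon_0$. Let $F$ be the set of equations of $P$. Use Remark \ref{equations} to choose $\epsilon$ such that contractions with $\varphi<\epsilon$ are within $\delta/4$ of an $\epsilon_0$-solution of $P$. Then (2) follows from the density of the unitaries of $\Alg$.

For (1), lifting gives a solution of $P$ in $\R$ in which $z$ has the law of $a$. Since $a$ generates a finite-dimensional algebra, we can conjugate this solution so that $z=a$. Now approximate its other entries by contractions in $\Alg$.
\end{proof}

\subsection{Factors with the Jung property}

We need the following form of a lemma of Kripke \cite{Kripke}.

\begin{lemma}\label{flexible}
Let $\mathsf T$ be a consistent c.e.\ extension of Peano arithmetic. There is a program $\prog_0$ such that, for every $n$, the sentence ``$\prog_0$ halts with output $n$'' is consistent with $\mathsf T$.
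\end{lemma}

\begin{proof}
By the recursion theorem, let $\prog_0$ search for a refutation in $\mathsf T$ of one of these sentences and output the corresponding $n$. If the search succeeded, then $\mathsf T$ would refute a true $\Sigma_1$ sentence, which it also proves.
\end{proof}

\begin{thm}\label{jung}
Let $N$ be separable and $\R^\UU$-embeddable, and let $T$ be an effective universal theory that holds in $\R$. Then $N$ embeds into a separable II$_1$ factor $E\models T$ with the Jung property.
\end{thm}

\begin{proof}
We first observe that there is a fixed polynomial $f_0$ such that every contraction in $\Alg$ is a limit of values of $f_0$ at tuples of real symmetries in $\Alg$. Indeed, a real contraction $x$ is a block of the real symmetry
\[
\begin{pmatrix}h&\sqrt{1-h^2}\\ \sqrt{1-h^2}&-h\end{pmatrix},
\qquad\text{where } h:=\begin{pmatrix}0&x\\x^*&0\end{pmatrix}.
\]
So $x$ is a fixed polynomial in this symmetry and the Pauli symmetries of the two new tensor legs. Rational symmetries are dense among real ones, and a general contraction is treated by taking real and imaginary parts entrywise.

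Code $\Alg$ in arithmetic. Let $\mathsf T$ consist of Peano arithmetic and sentences expressing the following facts about $\Alg$.
\begin{enumerate}
\item[(a)] It is a $*$-algebra with a positive normalized trace. Operator norm bounds behave in the usual way under the algebra operations, and $\|x\|\leq r$ implies $\|xy\|_2\leq r\|y\|_2$.
\item[(b)] If $\|x\|\leq r$, then $\|xh(x^*x)\|\leq1$, for each rational polynomial $h$ with $\lambda h(\lambda)^2\leq1$ on $[0,r^2]$.
\item[(c)] For every $x$ there is a unitary $u$ with $\|[x,u]\|_2\geq\|x-\tau(x)\|_2$.
\item[(d)] The observation about $f_0$ holds.
\item[(e)] For each $(\prog,\ell,\delta)$, the formula $\varphi$ and the number $\epsilon$ computed in Proposition \ref{determine} have the property stated there.
\item[(f)] No tuple of contractions has its law in one of the basic open sets enumerated as being omitted by all models of $T$.
\end{enumerate}
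This is a c.e.\ set of true sentences; for (c), average over the Pauli group. Let $\prog_0$ be given by Lemma \ref{flexible}.

Let $(c_i)$ be a sequence of contractions that generates $N$. Any finitely many of its moments can be approximated by those of a finite sequence of contractions in $\Alg$. By Lemma \ref{flexible} and the compactness theorem, there is a model $\MM\models\mathsf T$ in which $\prog_0$ outputs a sequence of contractions of nonstandard length, whose entries with standard indices have moments infinitely close to those of $(c_i)$.

Call an element of $\MM$ \emph{named} if it is the output in $\MM$ of a standard program. These are the $\Sigma_1$-definable elements familiar from the model theory of arithmetic \cite{Kaye}. There are countably many of them. If a $\Sigma_1$ formula with named parameters has a witness in $\MM$, then it has a named witness, since a standard program can compute the parameters and then search.

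Let $E_0$ consist of the named elements of $\Alg^\MM$ whose operator norm is bounded by a standard integer. By (a), this is a $*$-algebra over $\mathbb Q(i)$ on which the standard part of $\tau$ is a positive trace, and left multiplication by each element is bounded. Let $E$ be the separable tracial von Neumann algebra given by the GNS construction. The entries with standard indices of the output of $\prog_0$ lie in $E_0$, so $N$ embeds into $E$.

By Kaplansky's theorem, the elements $x\in E_0$ whose images have norm less than $1$ are dense in the unit ball of $E$. Apply (b) with $h$ close to $1$ on $[0,1]$. We see that the elements of $E_0$ that are contractions \emph{in $\MM$} are also dense in the unit ball of $E$. It follows from (f) that $E\models T$. By (c) and the existence of named witnesses, $E$ is a factor. It contains $\R$, so it is of type II$_1$. By (d), it is generated by the real symmetries of $E_0$.

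Let $\theta:E\to E^\UU$ be an embedding. Fix an $\ell$-tuple $a$ of real symmetries in $E_0$ and a rational $\delta>0$. The tuple $a$ is the output in $\MM$ of some standard program $\prog$. Let $\varphi$ and $\epsilon$ correspond to $(\prog,\ell,\delta)$; both are standard. By (e), there is a tuple $y$ of named contractions with $\varphi(a,y)\leq\epsilon/2$ in $E$. Hence $\varphi(\theta(a),\theta(y))\leq\epsilon/2$ in $E^\UU$.

Represent $(\theta(a),\theta(y))$ by a sequence $(x_n,y_n)$ of tuples of named contractions. For $\UU$-almost all $n$, the inequality $\varphi(x_n,y_n)<\epsilon$ holds in $\MM$. By (e), there are named unitaries $u_n$ with $d(u_nx_nu_n^*,a)\leq\delta$ in $E$. Thus $\theta$ is approximately unitarily conjugate to the diagonal embedding on every finite set of generators. By countable saturation, the two embeddings are unitarily conjugate.
\end{proof}

\subsection{From the Jung property to enforceability}

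For locally universal factors, the next lemma is due to Peterson \cite{Peterson}. We give a direct strategy in the general case.

\begin{lemma}\label{strategy}
A separable II$_1$ factor $E$ with the Jung property is the enforceable model of $\Th_\forall(E)$.
\end{lemma}

\begin{proof}
Let $b$ be a tuple of contractions in $E$ and let $\delta>0$. We claim that there is a finite set $q(x,y)$ of strict inequalities, satisfied in $E$ with $x=b$, such that in every realization in $E$ the tuple $x$ is within $\delta$ of a unitary conjugate of $b$. If not, extend $b$ to a generating sequence and take counterexamples that approximate its law more and more closely. They define an embedding $E\to E^\UU$ that is not conjugate to the diagonal one.

Every condition is satisfiable in $E$, since separable models of $\Th_\forall(E)$ embed into $E^\UU$. Let $(d_n)$ list a dense subset of the unit ball of $E$, with each term repeated infinitely often. At her $n$th turn, $\exists$ chooses an interpretation $b^n$ in $E$ of finitely many constants that satisfies the current condition. It covers the constants of $b^{n-1}$, all constants played so far, the first $n$ constants, and a new constant interpreted as $d_n$. She adds the inequalities $q$ for $b^n$ and $\delta=2^{-n}$, with new constants for $y$. She also adds inequalities specifying more and more of the law of $b^n$, with errors tending to $0$ as $n\to\infty$.

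Whatever $\forall$ replies, she can conjugate a realization of his condition so that it is within $2^{-n}$ of $b^n$, and extend it to $b^{n+1}$. The interpretations of each constant then converge. Their limits are dense in the unit ball of $E$ and have the law determined by the play. So the compiled structure is isomorphic to $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Theorem \ref{jung} and Lemma \ref{strategy}, it only remains to count. By \cite{NPS}, there is a family of continuum many separable $\R^\UU$-embeddable factors, of which any separable II$_1$ factor contains at most countably many. So Theorem \ref{jung} produces continuum many isomorphism classes. Their universal theories are distinct, because a theory has at most one enforceable model.
\end{proof}

\section{Effective theories}

\subsection{A rigid family of laws}

For laws $\mu,\nu$, let $W(\mu,\nu)$ be the least value of $d(a,b)$ over realizations $a,b$ in a common tracial von Neumann algebra. This is a version of the Wasserstein distance of \cite{BV}. Amalgamated free products give the triangle inequality. By compactness, the minimum is attained and closed $W$-balls are closed in the topology of moments.

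Let $\Gamma\leq\mathrm{SL}_5(\F_2[t])$ consist of the matrices
\[
\begin{pmatrix}1&*&*\\0&g&*\\0&0&1\end{pmatrix},\qquad g\in\mathrm{SL}_3(\F_2[t]).
\]
It is generated by finitely many elementary matrices $g_1,\dots,g_\ell$, which are involutions, and it has solvable word problem. The elementary matrices $\zeta_n:=e_{15}(t^n)$ are independent central involutions.

The group $\mathrm{SL}_3(\F_2[t])\ltimes\F_2[t]^3$ has property (T), being a lattice in the corresponding group over $\F_2((t^{-1}))$ \cite[Chapter 1]{BHV}. Every element of $\Gamma$ is a product of boundedly many elements of two copies of this group, since each $e_{15}(f)$ is a commutator of a row element and a column element. So there is $\kappa$ such that
\[
\sup_{g\in\Gamma}\|g\xi-\xi\|\leq\kappa\max_i\|g_i\xi-\xi\|
\]
for every vector $\xi$ in a unitary representation of $\Gamma$.

Let $\mu,\mu'$ be the laws of the generators in two tracial representations $\pi,\pi'$ of $\Gamma$, and write $\mu(g):=\tau(\pi(g))$. Realize both in a common algebra, and apply the inequality to the vector $1$ and the representation $x\mapsto\pi(g)x\pi'(g)^*$. We obtain
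\begin{equation}\label{rigid}
\sup_{g\in\Gamma}|\mu(g)-\mu'(g)|\leq\kappa W(\mu,\mu').
\end{equation}
This use of property (T) follows the separability arguments of \cite{Ozawa,NPS}. We combine it with recursion theory, as is done in the proof that there is no enforceable group \cite{Hodges,GKL}.

Fix disjoint c.e.\ sets $I,J\subseteq\mathbb N$ that no computable set separates. Let $\mathcal E$ be the c.e.\ set of equations in symmetries $z_1,\dots,z_\ell$ that consists of the relations of $\Gamma$, together with $\zeta_n=1$ for $n\in I$ and $\zeta_n=-1$ for $n\in J$. Every finite subset of $\mathcal E$ has a solution in a matrix algebra. To find one, reduce $\Gamma$ modulo a high power of $t$ and cut down the regular representation by a central projection.

\subsection{Omitting separable algebras}

In this subsection, $T$ is an effective theory with a model that is not of type I. Fix a rational $\lambda>0$ that is at most the trace of the type II$_1$ summand of this model. Let $\KK$ be the effectively closed set of laws $\mu$ of tracial representations of $\Gamma$ such that
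\[
\mu(\zeta_n)=1\ \text{ for } n\in I,\qquad \mu(\zeta_n)\leq1-\lambda\ \text{ for }n\in J .
\]
Fix a rational $r>0$ with $6\kappa r<\lambda/3$ and an $\ell$-tuple $c$ of distinct constants.

\begin{lemma}\label{opening}
There is a condition $p_0$ that forces $W(\law(c),\KK)\leq r$.
\end{lemma}

\begin{proof}
Let $e$ be an enumerator that prints the systems of Lemma \ref{coding} for the equations in $\mathcal E$. By the recursion theorem, we may assume that $e$ knows the pair $(P,\epsilon)$ that Proposition \ref{tower} assigns to $(e,\ell,r/2)$. Let $e$ halt, returning $1$, if it ever verifies the following statement:
\begin{quote}
No model $N$ of $T$ contains a projection $q$ with $\tau(q)\geq\lambda$ and a solution of $P$ in $qNq$.
\end{quote}
This asserts that an effectively closed set of laws is empty, so $e$ halts if and only if it is true.

Suppose that $e$ halts. The finitely many relations that it has printed have a solution in $\R$, which lifts to a solution of $P$ in $\R$. But $\R$ embeds into the type II$_1$ summand of our model, so the statement is false. This is a contradiction. Hence $e$ does not halt, and some model of $T$ contains such a projection $q$ and such a solution.

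Let $p_0$ say, to high accuracy, that certain constants are such a projection and solution and that $c_i=z_i+1-q$. Embed a structure compiled from a play containing $p_0$ into a McDuff factor $M$. By functional calculus and Remark \ref{equations}, there are a projection $q'$ with $\tau(q')\geq\lambda/2$ and an $\epsilon$-solution of $P$ in $q'Mq'$ whose distinguished part $z'$ satisfies $d(c,z'+1-q')\leq r/2$. By Proposition \ref{tower}(2), there is a solution $z''$ of $\mathcal E$ in $q'Mq'$ within $r/2$ of $z'$. The law of $z''+1-q'$ belongs to $\KK$.
\end{proof}

\begin{lemma}\label{omit}
If $W(\mu,\KK)\leq r$, then $W(\law(c),\mu)>r$ is enforceable.
\end{lemma}

\begin{proof}
Suppose that $\forall$ opens with $p$. Strengthen $p$ to a satisfiable finite set of weak inequalities with rational bounds. The laws of $c$ in models of $T$ that satisfy these inequalities form a nonempty effectively closed set $\KK_1$. If one of these laws lies outside the closed $r$-ball about $\mu$, then $\exists$ can exclude that ball with finitely many inequalities. So suppose that $\KK_1$ is contained in the ball.

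The set $\KK_2:=\{\nu\in\KK: W(\nu,\KK_1)\leq2r\}$ is then nonempty and has diameter at most $6r$. It is effectively closed, being a projection of an effectively closed set of joint laws. By \eqref{rigid}, for each $n$ at least one of the sets
\[
\{\nu\in\KK_2:\nu(\zeta_n)\geq1-\lambda/3\},\qquad
\{\nu\in\KK_2:\nu(\zeta_n)\leq1-2\lambda/3\}
\]
is empty. Search until one of them is found to be empty. For $n\in I$ this must be the second set, and for $n\in J$ it must be the first. We have computably separated $I$ from $J$, a contradiction.
\end{proof}

\begin{thm}\label{noembed}
For every separable tracial von Neumann algebra $N$, the condition $p_0$ forces that the compiled structure does not embed into $N$. If $T$ has JEP, then this property is enforceable.
\end{thm}

\begin{proof}
The laws realized in $N$ that are within $r$ of $\KK$ form a $W$-separable set. Apply Lemma \ref{omit} to each member of a countable dense subset, and take the conjunction with Lemma \ref{opening}. Then $p_0$ forces that the law of $c$ is not realized in $N$. If $T$ has JEP, then $\exists$ can add a copy of $p_0$ on new constants to any opening move.
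\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose that $E$ is enforceable for $T$. By Theorem \ref{noembed} with $N=E$, every model of $T$ is of type I. Since $\forall$ may open with any condition, every model of $T$ embeds into an ultrapower of $E$. As $E\models T_\forall$, it follows that $T$ has JEP.

Conversely, assume (2). It is enforceable that the compiled structure is a model of both $T_\forall$ and the complete theory $T^f$. Such a model is a subalgebra of a finite type I algebra, so it is of type I. A separable tracial algebra of type I is determined by the traces of its homogeneous summands and of the minimal central projections in each summand, counted with multiplicity. These data do not change on passing to an ultrapower. By the Keisler--Shelah theorem, the separable models of $T_\forall\cup T^f$ are therefore all isomorphic, and this algebra is enforceable.
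\end{proof}

\begin{cor}
If a II$_1$ factor $E$ is the enforceable model of its universal theory, then $\Th_\forall(E)$ is not effective. In particular, no locally universal II$_1$ factor has the Jung property.
\end{cor}

An algebra that contains a locally universal algebra is itself locally universal. So the embeddability hypothesis in Theorem \ref{A} cannot simply be deleted. It is not necessary either: by \cite{AKE}, none of the non-hyperfinite factors that we have constructed is $\R^\UU$-embeddable. We do not know where the boundary lies.

\begin{question}
Which separable tracial von Neumann algebras embed into a II$_1$ factor that is the enforceable model of its universal theory?
\end{question}

\begin{thebibliography}{99}

\bibitem{AM} J. Arulseelan and A. Manzoor, \emph{The universal theory of locally universal tracial von Neumann algebras is not computable}, arXiv:2508.21709.

\bibitem{AGKE} S. Atkinson, I. Goldbring, and S. Kunnawalkam Elayavalli, \emph{Factorial relative commutants and the generalized Jung property for II$_1$ factors}, Adv. Math. \textbf{396} (2022).

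\bibitem{AKE} S. Atkinson and S. Kunnawalkam Elayavalli, \emph{On ultraproduct embeddings and amenability for tracial von Neumann algebras}, Int. Math. Res. Not. (2021).

\bibitem{BHV} B. Bekka, P. de la Harpe, and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem{BS} E. Ben-Sasson and M. Sudan, \emph{Short PCPs with polylog query complexity}, SIAM J. Comput. \textbf{38} (2008).

\bibitem{BP} I. Ben Yaacov and A. P. Pedersen, \emph{A proof of completeness for continuous first-order logic}, J. Symbolic Logic \textbf{75} (2010).

\bibitem{BV} P. Biane and D. Voiculescu, \emph{A free probability analogue of the Wasserstein metric on the trace-state space}, Geom. Funct. Anal. \textbf{11} (2001).

\bibitem{Connes} A. Connes, \emph{Classification of injective factors}, Ann. of Math. \textbf{104} (1976), 73--115.

\bibitem{DM} S. Douglas and N. Mghirbi, \emph{A trace costs one quantifier: the exact complexity of perfect play in nonlocal games}, arXiv:2611.10481.

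\bibitem{FK} U. Feige and J. Kilian, \emph{Two-prover protocols---low error at affordable rates}, SIAM J. Comput. \textbf{30} (2000).

\bibitem{G} I. Goldbring, \emph{Enforceable operator algebras}, J. Inst. Math. Jussieu \textbf{20} (2021), 31--63; arXiv:1706.09048.

\bibitem{G2} I. Goldbring, \emph{Non-embeddable II$_1$ factors resembling the hyperfinite II$_1$ factor}, arXiv:2101.10467.

\bibitem{GH} I. Goldbring and B. Hart, \emph{The universal theory of the hyperfinite II$_1$ factor is not computable}, arXiv:2006.05629.

\bibitem{GKL} I. Goldbring, S. Kunnawalkam Elayavalli, and Y. Lodha, \emph{Generic algebraic properties in spaces of enumerated groups}, Trans. Amer. Math. Soc. \textbf{376} (2023).

\bibitem{Hodges} W. Hodges, \emph{Building models by games}, Cambridge University Press, 1985.

\bibitem{MIP} Z. Ji, A. Natarajan, T. Vidick, J. Wright, and H. Yuen, \emph{$\mathrm{MIP}^*=\mathrm{RE}$}, arXiv:2001.04383.

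\bibitem{Tensor} Z. Ji, A. Natarajan, T. Vidick, J. Wright, and H. Yuen, \emph{Quantum soundness of testing tensor codes}, Discrete Analysis 2022:17; arXiv:2111.08131.

\bibitem{Jung} K. Jung, \emph{Amenability, tubularity, and embeddings into $\R^\omega$}, Math. Ann. \textbf{338} (2007).

\bibitem{Kaye} R. Kaye, \emph{Models of Peano arithmetic}, Oxford University Press, 1991.

\bibitem{KV} J. Kempe and T. Vidick, \emph{Parallel repetition of entangled games}, arXiv:1012.4728.

\bibitem{Kripke} S. Kripke, \emph{``Flexible'' predicates of formal number theory}, Proc. Amer. Math. Soc. \textbf{13} (1962).

\bibitem{Lin} J. Lin, \emph{$\mathrm{MIP}^{\mathrm{co}}=\mathrm{coRE}$}, arXiv:2510.07162.

\bibitem{MS} K. Mastel and W. Slofstra, \emph{Two prover perfect zero knowledge for $\mathrm{MIP}^*$}, arXiv:2404.00926.

\bibitem{MNY} H. Mousavi, S. S. Nezhadi, and H. Yuen, \emph{Nonlocal games, compression theorems, and the arithmetical hierarchy}, arXiv:2110.04651.

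\bibitem{NW} A. Natarajan and J. Wright, \emph{$\mathrm{NEEXP}\subseteq\mathrm{MIP}^*$}, Proceedings of FOCS 2019.

\bibitem{NPS} R. Nicoara, S. Popa, and R. Sasyk, \emph{On II$_1$ factors arising from $2$-cocycles of $w$-rigid groups}, J. Funct. Anal. \textbf{242} (2007).

\bibitem{Ozawa} N. Ozawa, \emph{There is no separable universal II$_1$-factor}, Proc. Amer. Math. Soc. \textbf{132} (2004).

\bibitem{Peterson} J. Peterson, \emph{On ultraproduct approximations and property (T) factors}, arXiv:2605.16669.

\bibitem{dlS} M. de la Salle, \emph{Spectral gap and stability for groups and non-local games}, arXiv:2204.07084.

\end{thebibliography}

\end{document}
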